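\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\wn}[1]{\|\widehat{1_{#1}}\|_1}
\newcommand{\bbz}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
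\title[An inverse Littlewood theorem]{An inverse Littlewood theorem for every power of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inverse Littlewood conjecture, recently proved by Alsalem, describes the sets $A$ of $N$ integers with $\|\widehat{1_A}\|_1\ll\log N$. We prove a structure theorem under the much weaker assumption $\|\widehat{1_A}\|_1\leq(\log N)^K$, where $K$ is any constant: up to $o(N)$ elements, $A$ is a union of $N^{o(1)}$ proper generalised arithmetic progressions of rank $(\log N)^{o(1)}$. This follows from an approximate idempotent theorem with subexponential bounds. In any abelian group, a finite set with $\|\widehat{1_A}\|_1\leq M$ is, up to $|A|/M$ elements, a union of $\exp(M^{o(1)})$ coset progressions of rank $M^{o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}
Let $A$ be a set of $N$ integers, let $\widehat{1_A}(\theta)=\sum_{n\in A}e^{-2\pi in\theta}$, and write
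\[\wn{A}=\int_0^1|\widehat{1_A}(\theta)|\,\mathrm{d}\theta.\]
Konyagin \cite{Ko81} and McGehee, Pigno, and Smith \cite{MPS81} proved Littlewood's conjecture that $\wn{A}\gg\log N$. Bloom and Green \cite{BG26} showed that a set with $\wn{A}\ll\log N$ has positive density on an arithmetic progression of length $N^c$. They conjectured that such a set is essentially a signed sum of boundedly many arithmetic progressions, and this has now been proved by Alsalem \cite{Al26a,Al26b}.

Many of the simplest sets of small norm lie outside this range. A typical generalised arithmetic progression of rank $r$, with equal sides, has norm of order $(\log N)^r$, and the intersection of two sets of logarithmic norm need only have polylogarithmic norm. This leads to the following question.

\begin{question}
Let $K$ be a large constant. What is the structure of a set of $N$ integers with $\wn{A}\leq(\log N)^K$?
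\end{question}

Recall that a \emph{coset progression of rank $r$} in an abelian group is a set
\begin{equation}\label{eq-cp}
\{x+h+n_1a_1+\cdots+n_ra_r: h\in H,\ 0\leq n_i<N_i\},
\end{equation}
where $H$ is a finite subgroup. It is \emph{proper} if these sums are distinct. In $\bbz$ the subgroup is trivial and \eqref{eq-cp} is a generalised arithmetic progression. Our first result says that these account for almost all of $A$.

\begin{theorem}\label{th-int}
Let $K\geq1$ and $\eps>0$, and let $N$ be sufficiently large in terms of $K$ and $\eps$. If $A$ is a set of $N$ integers with $\wn{A}\leq(\log N)^K$ then there are proper generalised arithmetic progressions $P_1,\ldots,P_m$, with $m\leq\exp((\log N)^\eps)$, such that
\[|A\mathbin{\triangle}(P_1\cup\cdots\cup P_m)|\leq N/(\log N)^K.\]
Each $P_i$ has rank at most $(\log N)^\eps$ and size at least $N\exp(-(\log N)^\eps)$, and satisfies $|P_i\setminus A|\leq|P_i|/(\log N)^K$.
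\end{theorem}

We record two consequences, which may be compared with the two corollaries in the introduction of \cite{BG26}.

\begin{corollary}\label{cor1}
Under the hypotheses of Theorem~\ref{th-int} there is an arithmetic progression $P$ of length at least $\exp((\log N)^{1-\eps})$ with $|A\cap P|\geq(1-(\log N)^{-K})|P|$.
\end{corollary}
\begin{proof}
We may suppose $\eps<1$. Apply the theorem with $\eps/2$, and split $P_1$ into arithmetic progressions parallel to its longest side. They are long enough, and one of them has the required density.
\end{proof}

\begin{corollary}\label{cor2}
Let $K,K'\geq1$ and let $N$ be sufficiently large. Every set of $N$ integers with $\wn{A}\leq(\log N)^K$ contains an arithmetic progression of length at least $(\log N)^{K'}$.
\end{corollary}
\begin{proof}
Apply Corollary~\ref{cor1} with $K+K'$ in place of $K$, and cut $P$ into blocks of length $\lceil(\log N)^{K'}\rceil$. One of the blocks lies in $A$.
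\end{proof}

\begin{remark}
Progressions of rank greater than one are needed in Theorem~\ref{th-int}. If $T$ is very large then $\{a+Tb:0\leq a,b<\sqrt N\}$ has norm $O((\log N)^2)$, but it meets each arithmetic progression of length at most $2N$ in $O(\sqrt N)$ points.
\end{remark}

\subsection{Earlier structural results}
The work closest to Theorem~\ref{th-int} is the following.
\begin{itemize}
\item Alsalem \cite{Al26a,Al26b} proved that if $\wn{A}\leq K\log N$ then $1_A$ agrees with a signed sum of $O_{K,\eta}(1)$ arithmetic progressions outside a set of size $N^\eta$. In that range his conclusion is much stronger than ours.
\item H\"older's inequality, the Balog--Szemer\'edi--Gowers theorem and the work of Sanders \cite{Sa12} show that a set as in Theorem~\ref{th-int} has density $(\log N)^{-O(K)}$ on a large progression of small rank. This is our starting point, but it says nothing about, for instance, a subset of $\{1,\ldots,2N\}$.
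\item Petridis \cite{Pe13} and Hanson \cite{Ha21} proved larger lower bounds for sets with multidimensional structure. Burgin and Mao \cite{BM26} found geometric restrictions on subsets of $\bbz^d$ of norm $N^{o(1)}$.
\item Bedert \cite{Be25} used bounds for the additive dimension of sets of small norm in his work on sum-free subsets.
\end{itemize}

\subsection{Subexponential bounds in the idempotent theorem}
For a finite subset $A$ of any abelian group we define $\wn{A}$ using the Haar probability measure on the dual. Green and Sanders \cite{GS08} made Cohen's idempotent theorem quantitative, and Sanders \cite{Sa20} showed that if $\wn{A}\leq M$ then $1_A$ is a signed sum of $\exp(M^{4+o(1)})$ indicators of cosets. Intervals show that at least $\exp(cM)$ cosets may be needed.

If a small error is allowed then almost-periodicity, as in \cite{CLS13}, describes a dense set $A$ using Bohr sets of rank about $M^2$. In $\mathbf{F}_2^n$ there is a related approximation by parity decision trees \cite{STV17}, and $1_A$ is known to be constant on some coset of codimension $O(M)$ \cite{TWXZ13}. All of these bounds lose at least a factor $\exp(cM)$. In $\bbz$, where $M\gg\log N$, that is at least a power of $N$, and for $M=(\log N)^K$ even a loss of $\exp(M^{1/K})$ is too much. Our main theorem removes this obstacle.

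\begin{theorem}\label{th-main}
Let $\eps>0$ and let $M$ be sufficiently large in terms of $\eps$. If $A$ is a finite subset of an abelian group with $\wn{A}\leq M$ then there are proper coset progressions $P_1,\ldots,P_m$, with $m\leq\exp(M^\eps)$, such that
\[|A\mathbin{\triangle}(P_1\cup\cdots\cup P_m)|\leq|A|/M.\]
Each $P_i$ has rank at most $M^\eps$ and size at least $\exp(-M^\eps)|A|$, and satisfies $|P_i\setminus A|\leq|P_i|/M$.
\end{theorem}

Theorem~\ref{th-int} follows on taking $M=(\log N)^K$ and replacing $\eps$ by $\eps/K$. In $\mathbf{F}_2^n$ the $P_i$ are simply cosets. The proof uses compactness, and gives no explicit threshold for $M$.

The idea is as follows. If $f$ takes the values $\pm1$ and $\|\widehat f\|_1$ is large then the identity $f^2=1$ says that there is a great deal of cancellation in $\widehat f*\widehat f$. We show that this forces many pairs of frequencies of $f$ to differ by elements of a single set of low rank. Localising $f$ merges these pairs and decreases the norm. Merging frequencies is also the method of \cite{STV17,TWXZ13}, where a step decreases the norm by an additive amount; here it removes a proportion $M^{-o(1)}$.

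If there were few such pairs, the frequencies would behave like monomials of bounded degree in independent variables. An inequality of Enflo says that the square of such a polynomial cannot be small. Most of our work, in Section~\ref{sec-cancel}, goes into constructing the variables. We end the paper with two conjectures.

\subsection*{Notation}
From now on $\eps\in(0,10^{-3})$ is fixed, implied constants may depend on it, and $o(1)$ refers to $M\to\infty$. We put
\[L=\log M,\qquad\delta=e^{-L^3},\]
and call a quantity \emph{negligible} if it is $O(\delta^c)$ for some absolute $c>0$. The letter $G$ denotes a finite abelian group and $\Gamma$ its group of characters, written additively. If $g=\sum_\gamma\mu(\gamma)\gamma$ then $\|g\|_A=\sum_\gamma|\mu(\gamma)|$.

Random variables take finitely many values, and distances between their laws are in total variation. A \emph{copy} of $X$ has the same law as $X$ but need not be independent of it. `With high probability' means with probability $1-o(1)$. A sequence of random variables is \emph{tight} if it is bounded in probability.

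\section{Information, boxes, and popular differences}\label{sec-prelim}
We write $\HH$, $\II$ and $\KL$ for entropy, mutual information and relative entropy. We also need the \emph{information density}
\[\imath(U;V\mid T)=\log\frac{\P(U,V\mid T)}{\P(U\mid T)\P(V\mid T)},\]
where the probability mass functions are evaluated at the random point $(U,V,T)$. It obeys the chain rule pointwise, its mean is $\II=\II(U;V\mid T)$, and $\E e^{-\imath}\leq1$. By the inequalities of Markov and Pinsker,
\begin{equation}\label{eq-dens}
\P(\imath\leq-t)\leq e^{-t}\qquad\text{and}\qquad\E|\imath|\leq\II+2\II^{1/2}.
\end{equation}
If $X$ takes at most $e^h$ values, and $(X,U)$ and $(X,U')$ are within distance $\eta$, then
\begin{equation}\label{eq-cont}
|\II(X;U)-\II(X;U')|\leq\eta h+2\eta^{1/2}.
\end{equation}
To see this, couple $U$ and $U'$ optimally given $X$ and condition on whether $U=U'$.

Let $X_1,X_2,\ldots$ be independent and identically distributed, let $B$ be independent of them, and put $Z_j=X_1+\cdots+X_j+B$. As observed by Kaimanovich and Vershik \cite{KV83}, the numbers $I_j=\II(X_1;Z_j)$ are non-increasing and are the increments of the entropy. Indeed the chain rule gives
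\begin{equation}\label{eq-sums}
I_j=\HH(Z_j)-\HH(Z_{j-1}),\qquad\II(X_1;X_2,\ldots,X_i\mid Z_j)=I_{j-i+1}-I_j.
\end{equation}

Our substitute for a subgroup of $\Gamma$ of low rank is a \emph{box of size $d$}, meaning a set
\[\cB=\{n_1\gamma_1+\cdots+n_d\gamma_d:|n_i|\leq2^d\}\]
together with its list of generators. An \emph{$r$-extension} of $\cB$ is obtained by appending at most $r$ generators, possibly zero, to the list. Thus the sumset $n\cB$ lies in a $\lceil\log_2n\rceil$-extension, and any $j$ different $r$-extensions lie in a common $jr$-extension. For non-empty $\Lambda\subseteq\Gamma$ put
\[\kappa_\Lambda(\xi)=|\Lambda\cap(\Lambda+\xi)|/|\Lambda|.\]
We call $\Lambda$ \emph{$\cB$-invariant} if $\kappa_\Lambda\geq1-\delta$ on $2\cB$.

\begin{lemma}\label{lem-inv}
Every box $\cB$ of size $d\leq M$ has an $O(L^3)$-extension which contains a $\cB$-invariant set.
\end{lemma}
\begin{proof}
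Since $|j\cB|\leq(2^{d+2}j)^d$, there is some $1\leq j\leq\delta^{-2}$ with $|(j+2)\cB|\leq(1+\delta)|j\cB|$. Take $\Lambda=j\cB$.
\end{proof}

Suppose that $\Lambda$ is a non-empty subset of a box $\cB_0$ of size at most $M^{1/2}$. We attach to this data random variables $B_t$, for $0\leq t\leq M^{1/2}$, called \emph{blurs}. The blur $B_0$ is uniform on $\Lambda$. Given $B_t$, with values in a box $\cB_t$, we obtain $B_{t+1}$ by adding an independent uniform element of a $\cB_t$-invariant set. By Lemma~\ref{lem-inv} we can arrange that $B_{t+1}$ lies in an $O(L^3)$-extension $\cB_{t+1}$ of $\cB_t$. Blurs are always independent of the other terms in a sum.

The increment $B_{t+1}-B_t$ \emph{absorbs} $2\cB_t$, in the following sense. If $(T,V)$ is independent of the increment and $V\in2\cB_t$, then adding $V$ to the increment changes its joint law with $(T,V)$ by at most $\delta$.

We call $\xi\in\Gamma$ \emph{$\alpha$-popular} for a random variable $W$ if
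\[\sum_w\min\big(\P(W=w),\P(W=w+\xi)\big)\geq\alpha.\]
The next lemma is a variant of known bounds for the dimension of a set of popular differences (compare \cite{SY11}).

\begin{lemma}\label{lem-pop}
Let $h\geq1$ and $0<\alpha\leq1$. Suppose that $W=V+B$, where $V$ takes at most $e^h$ values and $B$ lies in a box $\cB$. Then some $O(h/\alpha)$-extension of $\cB$ contains every $\xi$ which is $\alpha$-popular for $W$.
\end{lemma}
\begin{proof}
Let $s=\lceil h\rceil$. Choose popular elements $\xi_1,\ldots,\xi_r$ for as long as possible subject to
\[\xi_i\notin\Big\{\sum_{j<i}n_j\xi_j:|n_j|\leq1\Big\}+4s\cB.\]
It suffices to show that $r<28s/\alpha$, so suppose otherwise.

For each $i$ there is a copy $(V',B')$ of $(V,B)$ such that $V'+B'=V+B+\xi_i$ with probability at least $\alpha$. If this event occurs together with $(V,V')=(v,v')$ with positive probability, draw an edge of colour $i$ from $v$ to $v'$, weighted by that probability. Then $v'-v\in\xi_i+2\cB$. The total weight is at least $\alpha r$, and each colour has weight at most $2\P(V=v)$ at $v$. Successively deleting vertices which meet fewer than $\alpha r/4$ colours removes weight at most $\alpha r/2$. We are left with a non-empty graph in which every vertex meets at least $7s$ colours.

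Fix one of its vertices $v$, and consider walks of length $s$ from $v$ with distinct colours, edges being used in either direction. They realise at least $(6s)^s$ sequences of colours, and hence at least $6^s$ sets $S$ of colours. By averaging there are signs $\sigma_i$ such that at least $3^s$ of these sets are realised by walks which use colour $i$ only in direction $\sigma_i$. Such a walk ends in $v+\sum_{i\in S}\sigma_i\xi_i+2s\cB$. By the choice of the $\xi_i$, different sets $S$ give different endpoints. This is impossible, since $3^s>e^h$.
\end{proof}

\section{Sums with small entropy}
In this section and the next, $\Lambda\subseteq\cB_0$ and the blurs are as above, $X$ is a random element of $\Gamma$ taking at most $e^{L^2}$ values, and $X_1,X_2,\ldots$ are independent copies of $X$.

We first show that if a long sum has little entropy per term then $X$ has little entropy modulo a box. Cohen and Zakharov \cite{CZ25} proved a result in this spirit for two summands in $\mathbf{F}_2^n$. The proof below minimises a penalised entropy, as in \cite{GGMT25}, and uses conditioning to make variables nearly independent, as in \cite{RT12}.

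\begin{proposition}\label{prop-ent}
Let $L^2\leq j\leq M$ and suppose that
\[\HH(X_1+\cdots+X_j+B_1)-\HH(B_1)\leq j\Delta.\]
Then there are a copy $X'$ of $X$ and an $O(j^{13})$-extension $\cB'$ of $\cB_0$ such that $\II(X;X')\leq9\Delta$ and $\P(X-X'\notin\cB')\ll1/j$.
\end{proposition}
\begin{proof}
For a law $\nu$ let $I_{q,t}(\nu)=\II(X_1;X_1+\cdots+X_q+B_t)$, computed with independent $X_i$ of law $\nu$. For a random variable $E$ coupled with $X$, let $\nu_e$ be the law of $X$ given $E=e$, and put
\[\Phi(E)=\E I_{j,1}(\nu_E)+\tfrac12\II(X;E).\]
By \eqref{eq-sums}, $\Phi\leq\Delta$ when $E$ is constant. Choose $E$ so that $\Phi(E)$ is at most $\Delta$ and within $j^{-2}$ of its infimum. In particular $\II(X;E)\leq2\Delta$.

Fix $e$, and for the moment let the $X_i$ have law $\nu_e$. By the pigeonhole principle there is $q=q(e)\in[j^{11},2j^{11}]$ with $I_{q-j,2}(\nu_e)-I_{q,2}(\nu_e)\leq L^2j^{-10}$. Put $Z=X_1+\cdots+X_q+B_2$, and let $\nu_{e,Z}$ be the law of $X_1$ given $Z$. By \eqref{eq-sums} and Pinsker's inequality, the law of $(X_1,\ldots,X_j)$ given $Z$ is on average within $j^{-4}$ of $\nu_{e,Z}^{\otimes j}$. Let $S=X_1+\cdots+X_j+B_1'$, where $B_1'$ is a fresh independent copy of $B_1$. By \eqref{eq-cont},
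\[\E I_{j,1}(\nu_{e,Z})\leq\II(X_1;S\mid Z)+O(j^{-2})=\II(X_1;S,Z)-I_{q,2}(\nu_e)+O(j^{-2}).\]
Since $B_2-B_1$ absorbs $B_1'-B_1$, we may replace $Z$ on the right by $Z+B_1'-B_1$ with negligible error. This is $S$ plus an independent variable, so the first term becomes $I_{j,1}(\nu_e)$. Therefore
\[\Phi((E,Z))\leq\Phi(E)-\tfrac12\E I_{q,2}(\nu_E)+O(j^{-2}),\]
and the choice of $E$ gives $\E I_{q,2}(\nu_E)\ll j^{-2}$.

With $W=Z-X_1$, the quantity $I_{q,2}(\nu_e)$ is the $\nu_e$-average of $\KL(x+W\,\|\,Z)$. Let $T_e$ be the set of $x$ for which this divergence is at most $1/8$, so that $\P(X\notin T_E)\ll j^{-2}$. By Pinsker's inequality every element of $T_e-T_e$ is $\frac12$-popular for $W$. By Lemma~\ref{lem-pop}, $T_e-T_e$ lies in an $O(j^{12})$-extension of $\cB_2$.

This box depends on $e$, and it remains to find one which does not. Take independent copies $(X_i,E_i)$ of $(X,E)$ for $1\leq i\leq j$, and write $\mathbf E=(E_1,\ldots,E_j)$ and $S_i=X_1+\cdots+X_i+B_1$. As in \eqref{eq-sums}, the numbers $\II(X_1;S_i\mid\mathbf E)$ are non-increasing and have sum $\HH(S_j\mid\mathbf E)-\HH(B_1)\leq j\Delta$. Hence
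\[\II(X_1;S_j,E_1\mid E_2,\ldots,E_j)\leq3\Delta.\]
Resample $(X_1,\ldots,X_j,B_1)$ independently given $(S_j,\mathbf E)$, and denote the result by primes. Then
\[X_1-X_1'=\sum_{i=2}^j(X_i'-X_i)+B_1'-B_1.\]
With probability $1-O(1/j)$ we have $X_i,X_i'\in T_{E_i}$ for all $i$. In that case the right-hand side lies in an $O(j^{13})$-extension of $\cB_0$ which depends only on $E_2,\ldots,E_j$. These are independent of $X_1$, and by Markov's inequality we can fix their values so that both conclusions hold for $(X_1,X_1')$.
\end{proof}

\section{Cancellation in a convolution square}\label{sec-cancel}
For a polynomial $P$ with complex coefficients let $\|P\|$ be the sum of their absolute values. The following is due to Enflo \cite{En87}; see also \cite{BBEM90}. We include the short argument.

\begin{lemma}\label{lem-enflo}
For each $d$ there is $c_d>0$ such that $\|P^2\|\geq c_d\|P\|^2$ for every homogeneous polynomial $P$ of degree $d$, in any number of variables.
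\end{lemma}
\begin{proof}
It suffices to show that there are no sequences $P,Q$ of homogeneous polynomials of fixed degrees and norm $1$ with $\|PQ\|\to0$. Take such a pair with $\deg P$ least; clearly $\deg P\geq1$. For homogeneous $R$ we have $\sum_i\|\partial_iR\|=(\deg R)\|R\|$. The identity $P^2\partial_iQ=P\partial_i(PQ)-PQ\partial_iP$ therefore gives a normalised partial derivative $Q'$ of $Q$ with $\|P^2Q'\|\to0$. Repeating this until $Q'$ is constant, we find that some power of $P$ tends to zero.

Let $r\geq2$ be least such that $\|P^r\|\to0$ along a subsequence. Differentiating $P^r$ gives a normalised partial derivative $P'$ of $P$ with $\|P'P^{r-1}\|\to0$ along this subsequence. Since $\|P^{r-1}\|\gg1$, this contradicts the choice of $P$.
\end{proof}

The next proposition is the key input to Theorem~\ref{th-main}. It concerns a sequence of examples with $M\to\infty$, in which everything except $C$ and $\eps$ may vary.

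\begin{proposition}\label{prop-cancel}
Let $\theta:\Gamma\to\{z:|z|=1\}$, and suppose that $\II(X;X+B_0)\leq CL$ and
\begin{equation}\label{eq-nil}
\E\big|\E[\theta(X_1)\theta(X_2)\mid X_1+X_2+B_0]\big|=o(1).
\end{equation}
Then, along a subsequence, there are a copy $X'$ of $X$ and an $M^{2\eps}$-extension $\cB'$ of $\cB_0$ such that
\[\P(X-X'\in\cB')\geq\tfrac34\qquad\text{and}\qquad\E\,\theta(X)\overline{\theta(X')}=o(1).\]
\end{proposition}

To motivate the proof, suppose that $X=e_u+e_v$ is a random edge of a very large complete graph. If a long sum containing $X$ is written in a second way as $Y_1+\cdots+Y_b$, then the vertices $u$ and $v$ reappear in two of the $Y_i$. These two indices can be recognised without knowing the vertices, since deleting either one loses much information about $X$. In general we use such indices as the variables of a monomial attached to $X$.

\begin{proof}
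We identify $X$ with $X_1$. The function $J(s)=\II(X;X_1+\cdots+X_s+B_s)$ is non-increasing and at most $CL$. Pass to a subsequence on which $J(\lceil M^{1/n}\rceil)/L$ converges for every $n\geq3$. The limits are non-decreasing in $n$ and bounded. Taking $k=\lceil M^{1/n}\rceil$ with $n\to\infty$ slowly enough, we have $e^{\sqrt L}\leq k\leq M^{o(1)}$ and
\[\rho(\tau):=\limsup_{M\to\infty}\frac{J(k)-J(\lceil M^{2\tau}\rceil)}{L}\longrightarrow0\qquad\text{as }\tau\to0.\]
By \eqref{eq-sums} there are $a\in[k,2k]$ and $b\in[k^2,2k^2]$ such that the sums
\[Z=X_1+\cdots+X_a+B_k,\qquad Z^+=X_1+\cdots+X_b+B_{k+1}\]
satisfy
\begin{equation}\label{eq-indep}
\II(X_1;X_2\mid Z)+\II(X_1;X_2\mid Z^+)\leq2L^2/k=o(1).
\end{equation}
Let $Y=(Y_1,\ldots,Y_b)$ be obtained by resampling $(X_1,\ldots,X_b)$ independently given $Z^+$. The $Y_i$ are independent copies of $X$. With $U=X_1+X_2+B_0$ we have a Markov chain
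\[(X_1,X_2)\to U\to Z\to Z^+\to Y.\]
For $S\subseteq[b]=\{1,\ldots,b\}$ write $Y_S=(Y_i)_{i\in S}$ and $F(S)=\imath(X;Y_S)$, and write $Y_{-i}$ for $Y_{[b]\setminus\{i\}}$.

\smallskip
\emph{Step 1: boundedly many $Y_i$ carry almost all of the information.}
We use a planting argument of the kind used to prove the spread lemma in \cite{MNSZ22}. Fix a small $\tau>0$. Form an array $Y'$ with $b$ rows of length $\lceil M^\tau\rceil$ by placing $Y_i$ at a random position of row $i$ and filling the other positions with fresh copies of $X$.

Now $\sum Y_i-\sum_{i\leq b}X_i\in2\cB_{k+1}$. Let $s=\lceil M^{2\tau}\rceil$. Sum the entries of $Y'$, add further copies of $X$ to make $s$ terms, and add a fresh copy of $B_s$, which absorbs this discrepancy. This shows that
\[J(s)-o(1)\leq\II(X;Y')\leq\II(X;Y)\leq\II(X;Z)\leq J(k).\]
Since $\tau$ is arbitrary, it follows that
\begin{equation}\label{eq-plateau}
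\II(X;Z\mid Y)=\II(X;Z)-\II(X;Y)=o(L).
\end{equation}

The likelihood ratio $\exp\imath(X;Y')$ is the average of $\P(Y=y\mid X)/\P(Y=y)$ over all ways of selecting a sequence $y$ with one entry from each row of $Y'$. Suppose that a selection uses the planted position in exactly the rows in $S$. Averaging its term over the fresh entries gives $e^{F(S)}$, and the proportion of such selections is at most $M^{-\tau|S|}$. By Jensen's inequality,
\[\II(X;Y')\leq\E\log\sum_SM^{-\tau|S|}e^{F(S)}.\]
Let $S_\tau$ be a set, depending on $(X,Y)$, which maximises $F(S)-\frac12\tau L|S|$. As $b=M^{o(1)}$, we have $\sum_SM^{-\tau|S|/4}=1+o(1)$. Thus the last display is at most $\E[F(S_\tau)-\frac12\tau L|S_\tau|]+o(1)$. Writing $D_\tau=F([b])-F(S_\tau)$, we obtain
\[\E\big[D_\tau+\tfrac12\tau L|S_\tau|\big]\leq(\rho(\tau)+o(1))L.\]
For each fixed $S$ the difference $F([b])-F(S)$ is an information density, so $\E\exp(-D_\tau-\frac14\tau L|S_\tau|)\leq\sum_SM^{-\tau|S|/4}\leq2$. The negative part of $D_\tau+\frac14\tau L|S_\tau|$ therefore has mean at most $2$, and so
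\begin{equation}\label{eq-junta}
\E|S_\tau|\ll_{\tau,C}1,\qquad\E\max(D_\tau,0)\leq(\rho(\tau)+o(1))L.
\end{equation}

\smallskip
\emph{Step 2: the monomials.}
Put $p_i(X)=\imath(X;Y_i\mid Y_{-i})/L$. This is a function of $X$ and $Y$, and we suppress the dependence on $Y$. By the chain rule and the independence of the $Y_i$,
\[Lp_i(X)=\begin{cases}F(S)-F(S\setminus\{i\})+\imath(Y_i;Y_{[b]\setminus S}\mid X,Y_{S\setminus\{i\}})&\text{if }i\in S,\\ F([b])-F(S)-\imath(X;Y_{-i}\mid Y_S)&\text{if }i\notin S.\end{cases}\]
By \eqref{eq-dens} and a union bound, with high probability the last density in each line is at least $-(|S|+2)\log b$ for all $S$ and $i$. Take $S=S_\tau$ and use its maximality. With high probability,
\begin{equation}\label{eq-piv}
p_i(X)\geq\tau/3\quad(i\in S_\tau),\qquad p_i(X)\leq D_\tau/L+o(1)\quad(i\notin S_\tau).
\end{equation}
As $\tau$ may be arbitrarily small, \eqref{eq-junta} and \eqref{eq-piv} show that
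\begin{equation}\label{eq-tight}
\#\{i:p_i(X)\geq\sigma\}\text{ is tight for every fixed }\sigma>0.
\end{equation}
From now on fix $\tau$ with $\rho(\tau)<\eps/100$.

Let $(X_1^*,X_2^*)$ be obtained by resampling $(X_1,X_2)$ given $U$, independently of everything else. Interchanging the two pairs preserves their joint law with $U$ and $\Omega=(Z,Z^+,Y)$. We claim that with high probability
\begin{equation}\label{eq-subadd}
p_i(X_1^*)\leq p_i(X_1)+p_i(X_2)+o(1)\qquad\text{for all }i.
\end{equation}
Indeed the chain rule gives
\begin{multline*}
L\big(p_i(X_1^*)-p_i(X_1)-p_i(X_2)\big)=\imath(X_1^*;Y\mid X_1,X_2)+\imath(X_1;X_2\mid Y)\\
-\imath(X_1^*;Y_{-i}\mid X_1,X_2)-\imath(X_1;X_2\mid Y_{-i})-\imath(X_1,X_2;Y_i\mid X_1^*,Y_{-i}).
\end{multline*}
By \eqref{eq-dens}, with high probability the second line is at most $6\log b=o(L)$ for all $i$. Since $B_1-B_0$ absorbs $B_0$, \eqref{eq-cont} gives $\II(X_1^*;Y\mid X_1,X_2)\leq\II(X_1^*;Z^+\mid X_1,X_2)=o(1)$. By \eqref{eq-indep} and \eqref{eq-plateau},
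\[\II(X_1;X_2\mid Y)\leq\II(X_1,X_2;Z)-2\II(X;Y)=\II(X_1;X_2\mid Z)+2\II(X;Z\mid Y)=o(L).\]
Now \eqref{eq-subadd} follows from the second part of \eqref{eq-dens}.

Let $\sigma'\to0$ so slowly that it exceeds the error in \eqref{eq-subadd}, and that with high probability at most $L$ indices have $p_i(X)\geq\sigma'$. By \eqref{eq-tight} and averaging there is $\sigma\in[\tau/4,\tau/3]$, depending on $M$, such that with high probability no $p_i(X)$ lies in $[\sigma-2\sigma',\sigma)$. Let $\Pi(x)=\{i:p_i(x)\geq\sigma'\}$ if this set has at most $L$ elements, and $\Pi(x)=\emptyset$ otherwise. Define
\[\cH=\{i:\P(i\in\Pi(X)\mid Z^+,Y)\geq L^{-2}\},\qquad\Sigma(x)=\{i\in\Pi(x)\setminus\cH:p_i(x)\geq\sigma\}.\]
Then $|\cH|\leq L^3$ and $|\Sigma(X)|$ is tight.

If $X_1$ and $X_2$ were independent given $(Z^+,Y)$, the sets $\Pi(X_1)$ and $\Pi(X_2)$ would meet outside $\cH$ with probability at most $1/L$. By \eqref{eq-indep} and Pinsker's inequality, they are therefore disjoint outside $\cH$ with high probability. Suppose that all of these likely events occur, and let $i\in\Sigma(X_1^*)$. One of $p_i(X_1)$ and $p_i(X_2)$ is less than $\sigma'$. By \eqref{eq-subadd} the other is at least $\sigma-2\sigma'$, and hence at least $\sigma$. Thus $i\in\Sigma(X_1)\cup\Sigma(X_2)$. By symmetry we conclude that, with high probability,
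\begin{equation}\label{eq-hom}
\Sigma(X_1)\sqcup\Sigma(X_2)=\Sigma(X_1^*)\sqcup\Sigma(X_2^*).
\end{equation}

\smallskip
\emph{Step 3: the phase cancels on each monomial.}
Write $z^S=\prod_{i\in S}z_i$, and consider the random polynomial
\[P(z)=\E[\theta(X)z^{\Sigma(X)}\mid\Omega],\]
which has $\|P\|\leq1$. The law of $(X_1,X_2)$ given $\Omega$ is its law given $Z$. By \eqref{eq-indep} and then \eqref{eq-hom}, $P^2$ differs from
\[\E[\theta(X_1)\theta(X_2)z^{\Sigma(X_1^*)}z^{\Sigma(X_2^*)}\mid\Omega]\]
by a polynomial of expected norm $o(1)$. Here we may replace $\theta(X_1)\theta(X_2)$ by its expectation given $(U,\Omega,X_1^*,X_2^*)$, which is its expectation given $U$. So \eqref{eq-nil} yields $\E\|P^2\|=o(1)$.

Let $P_d$ be the part of $P$ of degree $d$. Considering the part of $P^2$ of degree $2d$ and using Lemma~\ref{lem-enflo}, we have $c_d\|P_d\|^2\leq\|P^2\|+2\sum_{i<d}\|P_i\|$. By induction $\E\|P_d\|=o(1)$ for each fixed $d$. Since $|\Sigma(X)|$ is tight,
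\[\E\big|\E[\theta(X)\mid\Omega,\Sigma(X)]\big|=\E\|P\|=o(1).\]
Let $E$ record the set $\Sigma(X)\cup\cH$ and the values of the $Y_i$ with $i$ in this set. Let $X'$ be obtained by resampling $X$ independently given $(Z,E)$. As $(Z,E)$ is determined by $(\Omega,\Sigma(X))$,
\[\E\,\theta(X)\overline{\theta(X')}=\E\big|\E[\theta(X)\mid Z,E]\big|^2=o(1).\]

\smallskip
\emph{Step 4: the difference $X-X'$ is popular.}
In this step, inequalities with an error $o(L)$ are asserted with high probability. For each value of $E$, the function
\[Q(x)=\sum_{S\subseteq\Sigma(X)\cup\cH}b^{-|S|}\P(X=x\mid Y_S)\]
has sum at most $e$. Hence $\E[Q(X)/\P(X\mid E)]\leq e$. By \eqref{eq-piv}, with high probability $S_\tau$ is one of the sets in the sum, and so
\[\imath(X;E)\geq F(S_\tau)-o(L).\]
Similarly $\E[b^{-|\Sigma(X)|}/\P(\Sigma(X)\mid\Omega)]\leq e$. Using \eqref{eq-dens} and \eqref{eq-plateau}, we get
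\[\imath(X;Z,E)\leq\imath(X;\Omega,\Sigma(X))+o(L)\leq\imath(X;Z)+o(L)\leq F([b])+o(L).\]
Subtracting,
\begin{equation}\label{eq-alpha}
\imath(X;Z\mid E)\leq D_\tau+o(L).
\end{equation}

Next, $E$ takes at most $e^{L^6}$ values and is a function of $(X,Z^+,Y)$. The variables $X_2,\ldots,X_b$ contain at least $k/3$ disjoint blocks of length $a-1$. Given $X$ these blocks are independent, and by symmetry they all have the same mutual information with $E$. Thus $\II(E;X_2,\ldots,X_a\mid X)\leq3L^6/k=o(1)$. Moreover $B_{k+1}-B_k$ absorbs $2\cB_k$, so $B_k$ is within $\delta$ of being independent of $(X_1,\ldots,X_b,Z^+,Y)$. By \eqref{eq-cont} we obtain
\begin{equation}\label{eq-beta}
\II(E;Z\mid X)=o(1).
\end{equation}

Since $X$ and $X'$ are independent given $(Z,E)$, the chain rule gives
\[\imath(X';Z\mid X)=\imath(X';Z\mid E)+\imath(E;Z\mid X)-\imath(X';X\mid E)-\imath(E;Z\mid X,X').\]
The first term has the same law as $\imath(X;Z\mid E)$. By \eqref{eq-dens}, \eqref{eq-junta}, \eqref{eq-alpha} and \eqref{eq-beta}, the right-hand side is at most $\eps L$ with probability at least $39/40$. Put $W=Z-X$ and $W'=Z-X'$. As $W$ is independent of $X$, the left-hand side equals $\imath(X,X';W)$. By symmetry the same bound holds for $\imath(X,X';W')$, and $W'$ has the law of $W$.

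With probability at least $9/10$, the pair $(X,X')$ takes a value $(x,x')$ given which both bounds hold with probability at least $1/2$. When they hold with $W=w$, they say that
\[\P(W=w\mid X=x,X'=x')\leq M^\eps\min\big(\P(W=w),\P(W=w+x-x')\big).\]
Summing over these $w$ shows that $x-x'$ is $\frac12M^{-\eps}$-popular for $W$. By Lemma~\ref{lem-pop} all such differences lie in an $O(kL^2M^\eps)$-extension of $\cB_k$, and this is an $M^{2\eps}$-extension of $\cB_0$.
\end{proof}

\section{Decreasing the local norm}
We now apply the last two sections to a function $f:G\to\{-1,1\}$. A \emph{window} $\beta=(x,\Lambda,\cB)$ consists of a point $x\in G$, a box $\cB$ and a non-empty set $\Lambda\subseteq\cB$. Its size is the size of $\cB$. We also write $\beta$ for the probability measure
\[\beta(z)=\frac1{|G||\Lambda|}\Big|\sum_{\gamma\in\Lambda}\gamma(z-x)\Big|^2.\]
By orthogonality and the Cauchy--Schwarz inequality,
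\begin{equation}\label{eq-window}
\E_{z\sim\beta}\,\xi(z-x)=\kappa_\Lambda(\xi),\qquad\|\beta(\cdot+t)-\beta\|_{\ell^1}\leq2\big(\E_{\gamma\in\Lambda}|\gamma(t)-1|^2\big)^{1/2}.
\end{equation}
An \emph{$r$-refinement} of $\beta$ is a random window $\beta_y=(y,\Lambda',\cB')$ with $y\sim\beta$, where $\cB'$ is a fixed $r$-extension of $\cB$ and $\Lambda'$ is a fixed $\cB$-invariant subset of $\cB'$. By \eqref{eq-window}, the measure $\E\beta_y$ is negligibly far from $\beta$.

For $1\leq C\leq L$ we define the local norm of $f$ by
\[\cK_C(\beta)=\min_g\big(\|g\|_A+M^C\|f-g\|_{L^2(\beta)}\big).\]
It is non-decreasing in $C$ and lies in $[1,M^C]$. Using the same $g$ for every $y$ shows that any refinement satisfies
\begin{equation}\label{eq-super}
\E\cK_C(\beta_y)\leq\cK_C(\beta)+\text{a negligible error}.
\end{equation}

\begin{proposition}\label{prop-step}
For every $C\geq1$ there is $C'=C'(C,\eps)\geq C$ such that the following holds for large $M$. If $\beta$ has size at most $M^{1/2}$ and
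\[\cK_C(\beta)\geq M^{4\eps},\qquad\cK_{C'}(\beta)\leq\min\big(M,M^\eps\cK_C(\beta)\big),\]
then $\beta$ has an $M^{150\eps}$-refinement with $\E\cK_{C'}(\beta_y)\leq(1-M^{-4\eps})\cK_{C'}(\beta)$.
\end{proposition}
\begin{proof}
If not, there is a sequence of counterexamples with $C$ fixed, $C'\to\infty$ and $C'\leq\sqrt L$. Implied constants may now depend on $C$, but not on $C'$. After a translation $\beta=(0,\Lambda,\cB_0)$; let $B_t$ be the associated blurs. Write $\cK=\cK_{C'}(\beta)$.

Take an optimal function in the definition of $\cK$, and sample $\lfloor e^{L^2}\rfloor$ of its characters with probabilities proportional to the absolute values of their coefficients (Maurey's method). This preserves the norm $\|\cdot\|_A$, and the mean square error is $O(M^2e^{-L^2})$. We obtain $g=\sum\mu(\gamma)\gamma$ with
\begin{equation}\label{eq-g}
\|g\|_A\leq\cK,\qquad\|g\|_A+M^{C'}\|f-g\|_{L^2(\beta)}\leq\cK+1,
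\end{equation}
in which each non-zero $|\mu(\gamma)|$ is at least $e^{-L^2}\|g\|_A$. Write $\mu=\theta|\mu|$ with $|\theta|=1$. We shall find a part of $\mu$ to which Proposition~\ref{prop-cancel} applies.

\smallskip
\emph{Step 1: much of $\mu$ lies on few translates of $2\cB_0$.}
By the Hahn--Banach theorem there is $\phi\in L^2(\beta)$ with $\|\phi\|_{L^2(\beta)}\leq M^C$, $\langle f,\phi\rangle_\beta=\cK_C(\beta)$, and $|\langle\gamma,\phi\rangle_\beta|\leq1$ for all $\gamma$. Let $\Xi=\{\gamma:|\langle\gamma,\phi\rangle_\beta|\geq1/M\}$. By \eqref{eq-g} we have $\langle g,\phi\rangle_\beta=\cK_C(\beta)+o(1)$, and so
\[\sum_{\gamma\in\Xi}|\mu(\gamma)|\geq\cK_C(\beta)-2\geq\tfrac12M^{-\eps}\cK.\]
Characters whose difference is outside $2\cB_0$ are orthogonal in $L^2(\beta)$. By Bessel's inequality, $\Xi$ is covered by $M^{2C+2}$ translates of $2\cB_0$.

\smallskip
\emph{Step 2: a nearly multiplicative truncation.}
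Restricting $\mu$ to $\Xi$ might destroy the cancellation in $\mu*\mu$, so we use a weight instead. Let $V_1,V_2,\ldots$ be independent with law $\nu=|\mu|/\|g\|_A$, and let $q_n$ be the law of $W_n=V_1+\cdots+V_n+B_1$. By \eqref{eq-sums} there is $n\in[M^{10\eps},2M^{10\eps}]$ with $\II(V_1;V_2\mid W_{n+1})\ll L^2M^{-10\eps}$. Let $W$ be an independent copy of $W_{n-1}$. On the supports of $\nu$ and $\nu*\nu$ respectively, define the non-negative functions
\[\ell(\gamma)=\KL(\gamma+W\,\|\,W_n),\qquad\ell_2(\xi)=\KL(\xi+W\,\|\,W_{n+1}).\]
Then
\[\ell(\gamma)+\ell(\gamma')-\ell_2(\gamma+\gamma')=\E\log\frac{q_{n-1}(W)q_{n+1}(W+\gamma+\gamma')}{q_n(W+\gamma)q_n(W+\gamma')},\]
which is the mean of $\imath(V_1;V_2\mid W_{n+1})$ given $(V_1,V_2)=(\gamma,\gamma')$. By \eqref{eq-dens},
\begin{equation}\label{eq-additive}
\E|\ell(V_1)+\ell(V_2)-\ell_2(V_1+V_2)|\ll LM^{-5\eps}.
\end{equation}

For any $V$ independent of $W$ and supported within the support of $\nu$,
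\begin{equation}\label{eq-ell}
\E\ell(V)=\II(V;V+W)+\KL(V+W\,\|\,W_n).
\end{equation}
Let $V$ have the law $\nu$ conditioned on $\Xi$. The first term is at most $(2C+2)L+o(1)$, by Step 1 and absorption, and the second is at most $\log(1/\nu(\Xi))$. Thus $\E\ell(V)\leq(2C+3)L$. With $\lambda=\eps/(2C+3)$, Jensen's inequality gives
\begin{equation}\label{eq-m}
m:=\sum_\gamma|\mu(\gamma)|e^{-\lambda\ell(\gamma)}\geq\tfrac12M^{-2\eps}\cK.
\end{equation}
Let $X$ have law $|\mu|e^{-\lambda\ell}/m$. It takes at most $e^{L^2}$ values. Since $\KL(X\,\|\,V_1)\geq0$, we have $\lambda\E\ell(X)\leq\log(\|g\|_A/m)$, and so $\II(X;X+W)\ll L$ by \eqref{eq-ell}. For $j=\lceil M^{11\eps}\rceil$, \eqref{eq-sums} now gives
\begin{equation}\label{eq-growth}
\HH(X_1+\cdots+X_j+B_1)-\HH(B_1)\leq\HH(W)-\HH(B_1)+j\II(X;X+W)\ll jL.
\end{equation}

\smallskip
\emph{Step 3: merging frequencies.}
We claim that for every copy $X'$ of $X$ and every $M^{149\eps}$-extension $\cB'$ of $\cB_0$,
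\begin{equation}\label{eq-nofold}
\E\,1_{X-X'\in\cB'}\Big(1-\kappa_\Lambda(X-X')\operatorname{Re}\theta(X)\overline{\theta(X')}\Big)\ll M^{-2\eps}.
\end{equation}
By Lemma~\ref{lem-inv} there is an $M^{150\eps}$-refinement $\beta_y$ whose set $\Lambda'$ is $\cB'$-invariant. Write $\chi=1_{X-X'\in\cB'}$. Since $m\P(X=\gamma)\leq|\mu(\gamma)|$, we can write
\[g(z)=g_0(z)+\tfrac m2\E\chi\big(\theta(X)X(z)+\theta(X')X'(z)\big),\qquad\|g_0\|_A=\|g\|_A-m\E\chi.\]
Define $g_y$ by replacing $X'(z)$ here with $X'(y)\overline{X(y)}X(z)$. By \eqref{eq-window}, $\|g-g_y\|_{L^2(\beta_y)}$ is negligible. For complex numbers $u,v$ of modulus $1$ we have $\frac12|u+v|\leq1-\frac14(1-\operatorname{Re}u\bar v)$, whence
\[\|g_y\|_A\leq\|g\|_A-\tfrac m4\E\chi\Big(1-\operatorname{Re}\theta(X)X(y)\overline{\theta(X')X'(y)}\Big).\]
Average over $y\sim\beta$ and use \eqref{eq-g}. If $\eta$ is the left-hand side of \eqref{eq-nofold}, we find that $\E\cK_{C'}(\beta_y)\leq\cK+2-m\eta/4$. As $\beta$ is a counterexample, $m\eta/4\leq M^{-4\eps}\cK+2$. Now \eqref{eq-nofold} follows from \eqref{eq-m} and $\cK\geq M^{4\eps}$.

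By \eqref{eq-growth} we may apply \eqref{eq-nofold} to the copy and the box given by Proposition~\ref{prop-ent}. For this copy $\II(X;X')\ll L$ and $\E\kappa_\Lambda(X-X')\geq1-O(M^{-2\eps})$. Hence $(X,X+B_0)$ and $(X,X'+B_0)$ are within distance $O(M^{-2\eps})$, and \eqref{eq-cont} gives
\begin{equation}\label{eq-small}
\II(X;X+B_0)\ll L.
\end{equation}

\smallskip
\emph{Step 4: using $f^2=1$.}
We verify \eqref{eq-nil}. Let $U=X_1+X_2+B_0$. The random variable $-\log(|\Lambda|\P(U))$ is non-negative, and has mean $O(L)$ by \eqref{eq-sums} and \eqref{eq-small}. Since $C'\to\infty$, with high probability $U$ lies in the set
\[\Upsilon=\{u:\P(U=u)\geq M^{-C'}/|\Lambda|\},\]
which has at most $M^{C'}|\Lambda|$ elements. The left-hand side of \eqref{eq-nil} is therefore
\[o(1)+\frac1{m^2|\Lambda|}\sum_{u\in\Upsilon}\Big|\sum_{\gamma+\gamma'\in u-\Lambda}\mu(\gamma)\mu(\gamma')e^{-\lambda\ell(\gamma)-\lambda\ell(\gamma')}\Big|.\]
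By \eqref{eq-additive} and \eqref{eq-m}, replacing the weight by $e^{-\lambda\ell_2(\gamma+\gamma')}$ costs $O(LM^{-\eps})$.

For fixed $u$ this new weight is constant up to a negligible error. Indeed $\ell_2(\xi)=-\HH(W)-\E\log q_{n+1}(\xi+W)$, the variables $\xi+W$ with $\xi\in u-\Lambda$ are within $\delta$ of each other, and $|\log q_{n+1}|\leq M^{O(1)}$ on the support of $q_{n+1}$. As the weight is at most $1$, we may discard it.

The inner sum divided by $|\Lambda|$ is now the coefficient of $u$ in $g^2w$, where $w=|\Lambda|^{-1}\sum_{\gamma\in\Lambda}\gamma$. Write $g^2w=w+(g^2-f^2)w$. By the Cauchy--Schwarz inequality and Parseval's identity, what remains is at most
\[m^{-2}\big(1+M^{C'/2}\|g^2-f^2\|_{L^2(\beta)}\big)\ll m^{-2}(1+M^{2-C'/2})=o(1).\]
This proves \eqref{eq-nil}.

In view of \eqref{eq-small} we can apply Proposition~\ref{prop-cancel}. For the resulting copy $X'$, \eqref{eq-nofold} shows that $\theta(X)\overline{\theta(X')}=1+o(1)$ with probability at least $\frac34-o(1)$. Its mean then has real part at least $\frac12-o(1)$, which is a contradiction.
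\end{proof}

\section{The structure theorem}
We first iterate Proposition~\ref{prop-step} until $f$ is locally almost constant.

\begin{proposition}\label{prop-iter}
Let $f:G\to\{-1,1\}$, and let $\beta=(x,\Lambda,\cB)$ be a window of size at most $M^\eps$ with $\cK_L(\beta)\leq M^{1/2}$. There are a random point $y\in G$ and a random proper coset progression $Q\subseteq G$ with the following properties, where $t$ is uniform on $Q$ given $(y,Q)$:
\begin{enumerate}
\item $Q$ has rank at most $M^{160\eps}$ and size at least $\exp(-M^{400\eps})|G|$;
\item $|\gamma(q)-1|\leq\delta$ for all $\gamma\in\cB$ and $q\in Q$;
\item the laws of $y$ and $y+t$ are negligibly far from $\beta$; and
\item $\P(f(y+t)\neq f(y))\ll M^{-1/2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $s=\lceil1/\eps\rceil$, $C_0=1$ and $C_{i+1}=C'(C_i,\eps)$. Starting from $\beta$ we refine repeatedly. We stop when $\cK_{C_0}<M^{4\eps}$, or $\cK_{C_s}>M$, or $\lceil M^{5\eps}\rceil$ refinements have been made. If we have not stopped then $\cK_{C_{i+1}}\leq M^\eps\cK_{C_i}$ for some $i<s$, and we use the refinement of Proposition~\ref{prop-step} with $C=C_i$. Every window has size at most $M^{156\eps}$. If $\beta^*$ is the final window then $\E\beta^*$ is negligibly far from $\beta$.

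By \eqref{eq-super} and Markov's inequality, the second stopping condition occurs with probability $O(M^{-1/2})$. By \eqref{eq-super} and H\"older's inequality, each refinement multiplies the geometric mean of $\cK_{C_0},\ldots,\cK_{C_s}$ by at most $1-cM^{-4\eps}$ in expectation, where $c=c(\eps)>0$. This mean is always at least $1$, so the third condition occurs with probability at most $M^{1/2}\exp(-cM^\eps)$. Hence $\cK_1(\beta^*)<M^{4\eps}$ with probability $1-O(M^{-1/2})$.

In that case there is $g$ with $\|g\|_A\leq M^{4\eps}$ and $\|f-g\|_{L^2(\beta^*)}\leq M^{4\eps-1}$. Sample $\lceil M^{9\eps}\rceil$ of its characters. By Hoeffding's inequality we obtain a combination $g^*$ of these characters, with $\|g^*\|_A\leq M^{4\eps}$, such that $|f-g^*|\leq\frac12$ outside a set of $\beta^*$-measure $O(1/M)$. Append these characters to the box of $\beta^*$. In the other cases leave the box alone.

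The resulting box $\cB^*$ has size $d\leq M^{160\eps}$. By \cite[Lemmas 4.20 and 4.22]{TV06}, a Bohr set of rank $d$ and radius $\rho<\frac12$ contains a proper coset progression of rank at most $d$ and size at least $(\rho d^{-2d})^d|G|$. Apply this to the generators of $\cB^*$, with $\rho=\delta/(2\pi d2^d)$, to obtain $Q$. Then (1) holds, and (2) holds for all $\gamma\in\cB^*$. Finally choose $y\sim\beta^*$. Property (3) follows from \eqref{eq-window}. So does (4), since $|g^*(y+t)-g^*(y)|\leq M^{4\eps}\delta<1$.
\end{proof}

To pass from $A$ to a function on a finite group we use the theorem of Sanders \cite[Theorem 1.1]{Sa12}: if $|S+S|\leq D|S|$ then $2S-2S$ contains a proper coset progression of rank $O(\log^62D)$ and size at least $\exp(-O(\log^72D))|S|$.

\begin{proof}[Proof of Theorem~\ref{th-main}]
Let $c>0$ be a small absolute constant and let $N=|A|$. We assume that $\wn{A}\leq M^c$, and prove the conclusion with $M^{-c}$ in place of $1/M$ and $M^{401\eps}$ in place of $M^\eps$. The theorem follows on renaming $M$ and $\eps$.

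Suppose that $A'\subseteq A$ and $|A'|\geq M^{-2c}N$. By H\"older's inequality,
\[|A'|\leq\|\widehat{1_{A'}}\|_4\|\widehat{1_A}\|_{4/3}\leq\|\widehat{1_{A'}}\|_4M^{c/2}N^{1/4},\]
so $A'$ has at least $M^{-4c}|A'|^3$ additive quadruples. The Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.31]{TV06} gives $S\subseteq A'$ with $|S|\geq M^{-O(c)}N$ and $|S+S|\leq M^{O(c)}|S|$, the constants being absolute. Let $P\subseteq2S-2S$ be given by Sanders's theorem. By the Pl\"unnecke--Ruzsa inequality, $|S-P|\leq M^{O(c)}N$. On average, $\lceil L|S-P|/|P|\rceil$ translates of $P$ by random elements of $S-P$ cover all but $|S|/M$ elements of $S$.

Remove $S$ from $A'$ and repeat, starting from $A'=A$. This covers all but $2M^{-2c}N$ elements of $A$ by proper coset progressions of rank $O(L^6)$ and size at least $e^{-O(L^7)}N$, whose total size is at most $M^{O(c)}N$. Fix one of them, $P$, written as in \eqref{eq-cp}.

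Let $G=H\times\prod_i\bbz/N_i\bbz$, let $n_i(z)\in[0,N_i)$ be the coordinates of $z\in G$, and let $\psi:G\to P$ be the natural bijection. Put $f=2\cdot1_A\circ\psi-1$. Apply Lemma~\ref{lem-inv} to the box generated by the characters $\chi_i(z)=e^{2\pi in_i(z)/N_i}$, obtaining an invariant set $\Lambda$ in an extension $\cB$. Let $u$ be uniform in $G$, let $\beta_u=(u,\Lambda,\cB)$, and let $z\sim\beta_u$. Then $z-u$ is independent of $u$, and $\E|\chi_i(z-u)-1|^2\leq2\delta$. A shift by $t$ in $\bbz/N_i\bbz$ wraps around for a proportion $|t|/N_i$ of starting points, so
\[\E|n_i(z)-n_i(u)|/N_i\leq2\sqrt\delta.\]

Given a character $\omega$ of the ambient group, let $\tilde\omega$ be the character of $G$ which agrees with $\omega$ on $H$ and sends the $i$th generator to an $N_i$th root of unity nearest to $\omega(a_i)$. Then
\[|\omega(\psi(z))-\omega(\psi(u))\tilde\omega(z-u)|\leq\pi\sum_i|n_i(z)-n_i(u)|/N_i.\]
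Make this substitution in the Fourier inversion formula for $1_A$. It gives functions $g_u$ on $G$ with $\|g_u\|_A\leq2M^c+1$ for which $\E\|f-g_u\|^2_{L^2(\beta_u)}$ is negligible. Hence $\cK_L(\beta_u)\leq M^{1/2}$ for all but a negligible proportion of $u$.

Choose such a $u$ at random and apply Proposition~\ref{prop-iter}. The laws of $y$ and $y+t$ are negligibly far from uniform. By (2), the $i$th coordinate of each element of $Q$ has a representative of absolute value at most $\lfloor\delta N_i\rfloor$. Except with negligible probability, $\lfloor\delta N_i\rfloor\leq n_i(y)<N_i-\lfloor\delta N_i\rfloor$ for all $i$. In that case $\psi$ is an injective Freiman homomorphism on $y+Q$, and $R=\psi(y+Q)$ is a proper coset progression of the same rank and size as $Q$.

Call a subset $R$ of $P$ \emph{good} if it is a proper coset progression satisfying the bounds in (1) and $|R\setminus A|\leq M^{-1/4}|R|$. By (4) and Markov's inequality, the probability that $\psi(y+t)\in A$ and $\psi(y+Q)$ is not good is $O(M^{-1/4})$. Writing $p(R)=\P(\psi(y+Q)=R)$, it follows that
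\[\sum_{\text{good }R\ni v}p(R)|P|/|R|\geq\tfrac12\]
for all but $O(M^{-1/4}|P|)$ points $v\in A\cap P$. Select each good $R$ independently with probability $\min(1,Lp(R)|P|/|R|)$. Each such $v$ is missed with probability at most $M^{-1/2}$, and the expected total size of the selected sets is at most $L|P|$. So there are good sets, of total size $O(L|P|)$, which cover all but $O(M^{-1/4}|P|)$ elements of $A\cap P$.

Do this for every $P$, and let $P_1,\ldots,P_m$ be all of the selected sets. Their total size is at most $M^{O(c)}N$, and each has size at least $\exp(-2M^{400\eps})N$. Hence $m\leq\exp(M^{401\eps})$. Finally,
\[|A\mathbin{\triangle}(P_1\cup\cdots\cup P_m)|\leq2M^{-2c}N+M^{O(c)-1/4}N\leq M^{-c}N,\]
provided that $c$ is small enough.
\end{proof}

\section{Speculations about sharper structure}
We have no reason to believe that the bounds in Theorem~\ref{th-main} are close to the truth. A cube $\{0,1\}^r\subset\bbz^r$ has norm $(4/\pi)^r$, and products of this kind suggest that the rank should be controlled by $\log M$.

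\begin{conjecture}
Theorem~\ref{th-main} holds with $(\log M)^{O(1)}$ in place of $M^\eps$.
\end{conjecture}

In $\mathbf{F}_2^n$ this is closely related to the log-rank conjecture for XOR functions, for which see \cite{TWXZ13}. New ideas seem to be needed, since the constant in Lemma~\ref{lem-enflo} deteriorates with the degree.

In the integers each long side of a progression should contribute a factor of about $\log N$ to the norm. This suggests the following strengthening of Theorem~\ref{th-int} and Corollary~\ref{cor2}, which we have not been able to prove.

\begin{conjecture}
If $A$ is a set of $N$ integers with $\wn{A}\leq(\log N)^K$ then, up to $o(N)$ elements, $A$ is a union of $N^{o(1)}$ generalised arithmetic progressions of rank $O_K(1)$. Moreover $A$ contains an arithmetic progression of length $N^{c_K}$, for some $c_K>0$.
\end{conjecture}

\begin{thebibliography}{99}
\bibitem{Al26a} A. E. Alsalem, \emph{A proof of the inverse and strong Littlewood conjectures}, arXiv:2612.03970.
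\bibitem{Al26b} A. E. Alsalem, \emph{The strong Littlewood conjecture for every $N$ and a simpler inverse theorem}, arXiv:2612.39753.
\bibitem{BBEM90} B. Beauzamy, E. Bombieri, P. Enflo, and H. L. Montgomery, \emph{Products of polynomials in many variables}, J. Number Theory 36 (1990), 219--245.
\bibitem{Be25} B. Bedert, \emph{Large sum-free subsets of sets of integers via $L^1$-estimates for trigonometric series}, arXiv:2502.08624.
\bibitem{BG26} T. F. Bloom and B. Green, \emph{Remarks on the inverse Littlewood conjecture}, Q. J. Math. 77 (2026), 541--552.
\bibitem{BM26} A. Burgin and J. Mao, \emph{Remarks on the geometry of sets in $\mathbb{Z}^d$ with small Fourier $L^1$ norm}, arXiv:2609.26619.
\bibitem{CZ25} A. Cohen and D. Zakharov, \emph{Moderate-doubling sets in $\mathbb{F}_2^n$ intersect subspaces}, arXiv:2512.19884.
\bibitem{CLS13} E. Croot, I. {\L}aba, and O. Sisask, \emph{Arithmetic progressions in sumsets and $L^p$-almost-periodicity}, Combin. Probab. Comput. 22 (2013), 351--365.
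\bibitem{En87} P. Enflo, \emph{On the invariant subspace problem for Banach spaces}, Acta Math. 158 (1987), 213--313.
\bibitem{GGMT25} W. T. Gowers, B. Green, F. Manners, and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025), 515--549.
\bibitem{GS08} B. Green and T. Sanders, \emph{A quantitative version of the idempotent theorem in harmonic analysis}, Ann. of Math. 168 (2008), 1025--1054.
\bibitem{Ha21} B. Hanson, \emph{Littlewood's problem for sets with multidimensional structure}, arXiv:2003.01561.
\bibitem{KV83} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.
\bibitem{Ko81} S. V. Konyagin, \emph{On the Littlewood problem}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 243--265.
\bibitem{MPS81} O. C. McGehee, L. Pigno, and B. Smith, \emph{Hardy's inequality and the $L^1$ norm of exponential sums}, Ann. of Math. 113 (1981), 613--618.
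\bibitem{MNSZ22} E. Mossel, J. Niles-Weed, N. Sun, and I. Zadik, \emph{A second moment proof of the spread lemma}, arXiv:2209.11347.
\bibitem{Pe13} G. Petridis, \emph{The $L^1$-norm of exponential sums in $\mathbb{Z}^d$}, Math. Proc. Cambridge Philos. Soc. 154 (2013), 381--392.
\bibitem{RT12} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA 2012, 373--387.
\bibitem{Sa12} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012), 627--655.
\bibitem{Sa20} T. Sanders, \emph{Bounds in Cohen's idempotent theorem}, J. Fourier Anal. Appl. 26 (2020), Paper 25.
\bibitem{SY11} I. D. Shkredov and S. Yekhanin, \emph{Sets with large additive energy and symmetric sets}, J. Combin. Theory Ser. A 118 (2011), 1086--1093.
\bibitem{STV17} A. Shpilka, A. Tal, and B. L. Volk, \emph{On the structure of Boolean functions with small spectral norm}, Comput. Complexity 26 (2017), 229--273.
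\bibitem{TV06} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\bibitem{TWXZ13} H. Y. Tsang, C. H. Wong, N. Xie, and S. Zhang, \emph{Fourier sparsity, spectral norm, and the log-rank conjecture}, Proc. FOCS 2013, 658--667.
\end{thebibliography}
\end{document}
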